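\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\title{The Fibonacci threshold for erasure list decoding\\
and a dichotomy for generalized Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every fixed $d$, the least list size with which binary
codes of length $n$ and redundancy $o(\log n)$ can be decoded from $d$
erasures is exactly the Fibonacci number $F_{d+1}$. The previous upper
bound was of order $2^d/\sqrt d$.

The method also determines which finite families of colour patterns can be
avoided by colouring the complete $k$-uniform hypergraph with $n^{o(1)}$
colours. The only obstructions are the patterns forced by repeated use of
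the Cauchy--Schwarz inequality. This proves the conjecture of Conlon, Fox,
Lee and Sudakov on the polynomial threshold of the Erd\H os--Gy\'arf\'as
function in every uniformity, Versteegen's conjecture on odd-Ramsey numbers
and linear graph codes, and Conlon's conjecture on uniquely coloured edges
in cliques.
\end{abstract}

\section{Introduction}

Logarithms are to base $2$. The Fibonacci numbers are $F_0=0$, $F_1=1$,
$F_{j+1}=F_j+F_{j-1}$. Unless stated otherwise, $n\to\infty$ with all other
parameters fixed.

\subsection{Erasure codes}

Following Alon \cite{Alon}, a \emph{$(d,L,n)$-code} is a set
$C\subseteq\{0,1\}^n$ with at most $L$ points in every $d$-dimensional
subcube. Its \emph{density} is $|C|/2^n$ and its \emph{redundancy} is
$n-\log|C|$. How small can $L$ be for a dense code?

Let $L(d)$ be the least $L$ for which the density can be bounded away from
$0$. Johnson and Talbot \cite{JT} proved $L(d)=\Omega(3^{d/3})$ and asked
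whether $L(d)=\binom d{\lfloor d/2\rfloor}$. Ellis, Ivan and Leader
\cite{EIL} showed that this fails for $d\ge4$. Alon \cite{Alon} proved that,
as $d\to\infty$,
\[
\Omega(d\,3^{d/3})\le L(d)\le(c+o(1))\binom d{\lfloor d/2\rfloor},
\qquad c\approx0.29,
\]
and that the first five values of $L(d)$ are $1,2,3,5,8$.

For a connected multigraph $G$, let $X(G)\subseteq\{0,1\}^{E(G)}$ be its set
of spanning trees. Zhu \cite{Zhu} proved that if $G$ has no $K_4$ minor, then
every subset of $\{0,1\}^n$ containing no copy of $X(G)$ in a subcube has
density $O(n^{-\eps})$, for some $\eps=\eps(G)>0$. This gives
$L(d)\ge F_{d+1}=\Theta((1.618\ldots)^d)$.

Zhu's lower bound thus applies to all codes of density $n^{-o(1)}$, that is,
of redundancy $o(\log n)$. To my knowledge, no upper bound of order smaller
than $2^d/\sqrt d$ was known for such codes. We determine the answer exactly.

\begin{theorem}\label{thm:codes}
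Fix $d\ge2$.
\begin{enumerate}
\item[(a)] There is $\eta=\eta(d)>0$ such that $\{0,1\}^n$ can be
partitioned into $\exp(O((\log n)^{1-\eta}))$ sets, each of which is a
$(d,F_{d+1},n)$-code.
\item[(b)] If $L<F_{d+1}$, then every $(d,L,n)$-code has redundancy at least
$2^{1-d}\log(n/d^2)$.
\end{enumerate}
Hence $(d,L,n)$-codes of density $n^{-o(1)}$ exist if and only if
$L\ge F_{d+1}$.
\end{theorem}

Part (a) is new. Part (b) is an explicit form of Zhu's bound, and we include
its short proof. Part (a) also gives the converse of Zhu's theorem.

\begin{corollary}\label{cor:zhu}
If a connected multigraph $G$ has a $K_4$ minor, then there are subsets of
$\{0,1\}^n$ of density $n^{-o(1)}$ containing no copy of $X(G)$.
\end{corollary}

The density of our codes tends to $0$. Whether $L(d)=F_{d+1}$ at constant
density remains open. Theorem~\ref{thm:codes} shows that no larger lower
bound can hold with a power saving in the density.

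\subsection{Colourings with $n^{o(1)}$ colours}

The codes are built from the case $k=2$ of the following colouring. A
$k$-subset of $T$ is \emph{uniquely coloured in $T$} if no other $k$-subset
of $T$ has its colour.

\begin{theorem}\label{thm:pair}
For all $p\ge k\ge2$ there are $\eta>0$ and a colouring of $\binom{[n]}k$
with $\exp(O((\log n)^{1-\eta}))$ colours that has the following property.
Every $T\subseteq[n]$ with $k\le|T|\le p$ contains distinct $u,v$ such that
every $k$-subset of $T$ containing $u$ and $v$ is uniquely coloured in $T$.
\end{theorem}

Iterating the construction gives a colouring that is locally as fine as any
colouring with $n^{o(1)}$ colours can be. A \emph{merge sequence} $\Pi$ on a
finite set $T$ is a sequence of partitions of $T$ that starts with the
singletons, merges two parts at each step, and ends with one part. For
$k$-subsets $e,e'$ of $T$, write $e\sim_\Pi e'$ if, in some partition of the
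sequence, $e$ and $e'$ meet the same $k$ distinct parts. Sets that meet the
same parts of one partition also meet the same parts of every later one, so
$\sim_\Pi$ is an equivalence relation. For $k=2$ there is one class for each
merge, namely the complete bipartite graph between the two merged parts.

\begin{theorem}\label{thm:main}
Fix $p\ge k\ge2$.
\begin{enumerate}
\item[(a)] There is a colouring $c$ of $\binom{[n]}k$ with $n^{o(1)}$
colours such that every nonempty $T\subseteq[n]$ with $|T|\le p$ has a merge
sequence $\Pi$ satisfying
\[
c(e)=c(e')\ \Longrightarrow\ e\sim_\Pi e'
\qquad\text{for all }e,e'\in\tbinom Tk.
\]
\item[(b)] Let $n$ be large and let $c$ be any colouring of $\binom{[n]}k$
with at most $n^{4^{-p}}$ colours. For every merge sequence $\Pi$ on $[p]$
there is an injection $\phi:[p]\to[n]$ satisfying
\[
e\sim_\Pi e'\ \Longrightarrow\ c(\phi(e))=c(\phi(e'))
\qquad\text{for all }e,e'\in\tbinom{[p]}k.
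\]
\end{enumerate}
\end{theorem}

Part (b) is a routine Cauchy--Schwarz argument. Part (a) says that there is
no other obstruction. To make this precise, call a partition of
$\binom{[p]}k$ a \emph{pattern}. A colouring \emph{contains} a pattern if
some injection $[p]\to[n]$ makes each of its classes monochromatic.
Different classes may receive the same colour. The following is immediate
from Theorem~\ref{thm:main}.

\begin{corollary}[Dichotomy]\label{cor:dich}
Let $\mathcal P$ be a family of patterns on $\binom{[p]}k$. If some member
of $\mathcal P$ refines $\sim_\Pi$ for some merge sequence $\Pi$, then every
colouring of $\binom{[n]}k$ avoiding $\mathcal P$ uses $n^{\Omega(1)}$
colours. Otherwise $\mathcal P$ can be avoided with $n^{o(1)}$ colours.
\end{corollary}

We deduce three conjectures.

\paragraph{The Erd\H os--Gy\'arf\'as function.}
Let $f_k(n,p,q)$ be the least number of colours in a colouring of
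$\binom{[n]}k$ in which every $p$-set spans at least $q$ colours. Conlon,
Fox, Lee and Sudakov \cite{grid} showed that $f_k(n,p,q)=n^{\Omega(1)}$ for
$q=\binom{p-1}{k-1}+1$. They conjectured that it is $n^{o(1)}$ for
$q=\binom{p-1}{k-1}$; see \cite[Conjecture 1.15]{JJ}. This was known for
$k=2$ \cite{CFLS}, where it answered a question of Erd\H os and Gy\'arf\'as
\cite{EG}. It was also known for $k=3$ with $p\le5$ \cite{grid}, and for
$p=k+1$ \cite{JJ}.

\paragraph{Odd-Ramsey numbers.}
For a graph $H$, let $r_H(n)$ be the least number of colours in an
edge-colouring of $K_n$ in which every copy of $H$ has some colour an odd
number of times. This parameter comes from Alon's work on graph codes
\cite{codes}. The largest density of a linear space of graphs on $[n]$, no
member of which is a copy of $H$, lies between $\Omega(r_H(n)^{-O(1)})$ and
$1/r_H(n)$ \cite{V}.

Call $H$ \emph{even-decomposable} if all its vertices can be removed by
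repeatedly deleting an independent set that meets an even number of the
remaining edges. Versteegen \cite{V} proved that $r_H(n)=n^{\Omega(1)}$ for
such $H$, and conjectured the converse. After work on small cliques (see
\cite{Yip,LYY}), the case where $H$ is a clique was recently settled by
Zhang \cite{Zhang}.

\paragraph{Unique colours.}
Conlon conjectured that $K_n$ has an edge-colouring with $n^{o(1)}$ colours
in which every $K_p$ has a colour appearing exactly once. The conjecture is
stated by Yip \cite{Yip}, who attributes the notion to Radoi\v ci\'c and
reports that Conlon proved the cases $p\le7$. It strengthens the clique case
of Versteegen's conjecture.

\begin{theorem}\label{thm:conj}
All three conjectures hold.
\begin{enumerate}
\item[(a)] For all $p\ge k\ge2$ there is $\eta>0$ with
$f_k\bigl(n,p,\binom{p-1}{k-1}\bigr)\le\exp(O((\log n)^{1-\eta}))$.
\item[(b)] If $H$ is not even-decomposable, then $r_H(n)=n^{o(1)}$.
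\item[(c)] For every $p\ge2$ there are $\eta>0$ and an edge-colouring of
$K_n$ with $\exp(O((\log n)^{1-\eta}))$ colours in which every $K_p$ has a
colour appearing exactly once.
\end{enumerate}
\end{theorem}

Section~\ref{sec:hit} is independent of the rest. It treats the other
problem of \cite{Alon}, and shows that all $d$-dimensional subcubes can be
met by a set of density at most $36d^22^{-d}$.

\subsection{Method}

As in Mubayi's colouring \cite{Mubayi}, vertices are strings, and the colour
of an edge records one coordinate together with the values of the edge
there. The new point is the choice of this coordinate. We use Reed--Solomon
codewords as the strings, so that each edge has only boundedly many
coordinates at which two of its vertices agree. This step was suggested by
the agreement graphs in \cite{grid}. The recorded coordinate is a common
out-neighbour of these agreement coordinates in a digraph with no short
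directed cycles. On any bounded set of vertices, the coincidences between
colours are then ordered, and the last of them can be removed by induction.

\section{Digraphs with no short cycles}

The existence of the following digraphs was proved by Anbalagan, Huang,
Lovett, Norin, Vetta and Wu \cite{AHL}, using a theorem of Haight
\cite{Haight} in additive number theory. We give a direct proof with a size
bound, by an induction in the spirit of Haight's. Loops count as cycles of
length $1$, and pairs of opposite arcs as cycles of length $2$.

\begin{lemma}\label{lem:digraph}
For all $g\ge1$ and $K\ge2$ there is a digraph with no directed cycle of
length at most $g$, in which every set of at most $K$ vertices has a common
out-neighbour. Its number of vertices $t$ satisfies
$\log t\le C_gK^{g(g+1)/2}$, where $C_g$ depends only on $g$.
\end{lemma}

\begin{proof}
For $g=1$, take the complete loopless digraph on $K+1$ vertices. Now let
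$g\ge2$, and let $D$ be the digraph for $g-1$, with vertex set $V$.

Choose maps $\chi_1,\dots,\chi_J:V\to\{0,\dots,g-1\}$ so that, for every
sequence of distinct vertices $v_0,\dots,v_{g-1}$, some $j$ satisfies
$\chi_j(v_i)=i$ for all $i$. Independent uniformly random maps fail with
probability at most $|V|^g\exp(-Jg^{-g})$. So we may take
$J=O_g(\log|V|)$.

Put $N=K^g+1$. The vertices of the new digraph are the tuples
$(v;A_1,\dots,A_J)$ with
\[
v\in V,\qquad A_j\subseteq[N],\qquad 1\le|A_j|\le K^{\chi_j(v)}.
\]
There is an arc from $(v;A_1,\dots,A_J)$ to $(w;B_1,\dots,B_J)$ when
$v\to w$ in $D$ and the following hold for every $j$:
\begin{enumerate}
\item[(i)] if $\chi_j(w)=\chi_j(v)+1$, then $A_j\subseteq B_j$;
\item[(ii)] if $\chi_j(v)=g-1$ and $\chi_j(w)=0$, then
$A_j\cap B_j=\emptyset$.
\end{enumerate}

Take at most $K$ new vertices, and let $w$ be a common out-neighbour in $D$
of their first entries. We choose each $B_j$ separately. Suppose that
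$\chi_j(w)=i\ge1$. The sets $A_j$ of the given vertices with
$\chi_j(v)=i-1$ have a union of size at most $K^i$. Let $B_j$ be this union,
or any singleton if the union is empty. Suppose instead that $\chi_j(w)=0$.
The sets $A_j$ of the given vertices with $\chi_j(v)=g-1$ have a union of
size at most $K^g<N$. Let $B_j$ be a singleton outside it. Then
$(w;B_1,\dots,B_J)$ is a common out-neighbour.

A directed cycle of length at most $g$ projects to a closed walk of the same
length in $D$. Since $D$ has no cycle of length at most $g-1$, this walk is
a cycle on $g$ distinct vertices $v_0,\dots,v_{g-1}$. Choose $j$ with
$\chi_j(v_i)=i$ for all $i$. By (i), the $j$th sets along the cycle form an
increasing chain of nonempty sets. By (ii), the last is disjoint from the
first. This is a contradiction.

Finally, $\log t\le\log|V|+JN=O_g(K^g\log|V|)$, which gives the size bound.
\end{proof}

\section{The basic colouring}\label{sec:basic}

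Fix $p\ge k\ge2$ and an integer $\ell\ge2$. Let $D$ be the digraph on $[t]$
given by Lemma~\ref{lem:digraph} with
\[
g=\binom pk,\qquad K=\binom k2\ell .
\]
Thus $t$ depends only on $p,k,\ell$. Put
$M=\max(t,\lceil n^{1/\ell}\rceil)$ and choose a prime $m$ with
$M\le m\le2M$. Assign distinct polynomials $P_u\in\F_m[z]$ of degree less
than $\ell$ to the elements $u\in[n]$. Choose distinct
$z_1,\dots,z_t\in\F_m$, and define
\[
h_s:[n]\to\F_m,\qquad h_s(u)=P_u(z_s)\qquad(s\in[t]).
\]
Two of the polynomials agree at fewer than $\ell$ points. So, for every
$k$-set $e$, the set
\[
B(e)=\{s\in[t]:h_s\text{ is not injective on }e\}
\]
has at most $K$ elements. Fix a common out-neighbour $\psi(e)$ of $B(e)$ in
$D$, and define
\[
c_0(e)=\bigl(\psi(e),\,h_{\psi(e)}(e)\bigr),
\]
where $h_s(e)$ denotes the image set. This colouring uses at most $tm^k$
colours.

\begin{lemma}\label{lem:fold}
Let $T\subseteq[n]$ with $k\le|T|\le p$. At least one of the following holds
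for $c_0$.
\begin{enumerate}
\item[(i)] Every $k$-subset of $T$ is uniquely coloured in $T$.
\item[(ii)] There is $s\in[t]$ such that $h_s$ is not injective on $T$, and
every $k$-subset of $T$ on which $h_s$ is not injective is uniquely coloured
in $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h_{\psi(e)}$ is injective on $T$, then $c_0(e)$ determines $e$ among the
$k$-subsets of $T$, so $e$ is uniquely coloured in $T$.

Let $S=\{\psi(e):e\in\binom Tk\}$. Since $|S|\le g$, the digraph $D[S]$ is
acyclic. Order $S$ so that all its arcs go forwards. If $h_s$ is injective
on $T$ for every $s\in S$, then (i) holds.

Otherwise, let $s$ be the last element of $S$ for which $h_s$ is not
injective on $T$. Suppose that $h_s$ is not injective on $e\in\binom Tk$.
Then $s\in B(e)$, so $s\to\psi(e)$ is an arc and $\psi(e)$ comes after $s$.
Hence $h_{\psi(e)}$ is injective on $T$, and $e$ is uniquely coloured in
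$T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Use $c_0$. In case (i) of Lemma~\ref{lem:fold}, any pair $u,v$ works. In
case (ii), take distinct $u,v\in T$ with $h_s(u)=h_s(v)$.

To count colours, put $a=g(g+1)/2$. Then
\[
\log(tm^k)=O_{p,k}\bigl(\ell^a+(\log n)/\ell\bigr).
\]
Taking $\ell=\lceil(\log n)^{1/(a+1)}\rceil$ gives the theorem with
$\eta=1/(a+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}(a) and (c)]
Part (c) is the case $k=2$ of Theorem~\ref{thm:pair}. For (a), use the
colouring of Theorem~\ref{thm:pair}. Let $|T|=j$ with $k\le j\le p$, and let
$u,v\in T$ be the pair it provides. Deleting $u$ from $T$ removes at least
$\binom{j-2}{k-2}$ colours. So every $p$-set spans at least
\[
\sum_{j=k}^p\binom{j-2}{k-2}=\binom{p-1}{k-1}
\]
colours.
\end{proof}

\section{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Fix $k$. Let $N_p(n)$ be the least number of colours in a colouring with the
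stated property. It is finite, since all colours may be distinct. We prove
$N_p(n)=n^{o(1)}$ by induction on $p$. Clearly $N_k(n)=1$.

Let $p>k$, fix $\ell\ge2$, and take $t,m,h_s,c_0$ from
Section~\ref{sec:basic}. Let $c'$ be a colouring of $\binom{\F_m}k$ with
$N_{p-1}(m)$ colours that has the property for $p-1$. Extend $c'$ by giving
one new colour to all sets of size less than $k$. Define
\[
c(e)=\bigl(c_0(e),\,c'(h_1(e)),\dots,c'(h_t(e))\bigr).
\]

We check the property for a set $T$ with $|T|\le p$. If $|T|<k$, or if case
(i) of Lemma~\ref{lem:fold} holds, then any merge sequence works. Otherwise,
take $s$ as in case (ii). The set $T'=h_s(T)$ has at most $p-1$ elements, so
it has a merge sequence $\Pi'$ witnessing the property for $c'$. Define
$\Pi$ on $T$ as follows. First merge within the fibres of $h_s$ until the
parts are exactly these fibres. Then merge the fibres as $\Pi'$ merges their
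images.

Suppose that $e\ne e'$ are $k$-subsets of $T$ with $c(e)=c(e')$. Neither is
uniquely coloured in $T$ by $c_0$, so $h_s$ is injective on each of them.
Thus $h_s(e)$ and $h_s(e')$ are $k$-subsets of $T'$, possibly equal, with
the same colour under $c'$. Hence $h_s(e)\sim_{\Pi'}h_s(e')$, which gives
$e\sim_\Pi e'$.

We have shown that
\[
N_p(n)\le t\,m^k\bigl(N_{p-1}(m)+1\bigr)^t.
\]
For fixed $\ell$, the number $t$ is constant and $m=\Theta(n^{1/\ell})$. By
induction, the right side is at most $n^{k/\ell+o(1)}$. Therefore
$\limsup_n\log N_p(n)/\log n\le k/\ell$. Since $\ell$ was arbitrary,
$N_p(n)=n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Extend $c$ by giving one new colour to all sets of size less than $k$. Let
$r\le n^{4^{-p}}+1$ be the total number of colours, and put $b=2^p$. Given a
merge sequence $\Pi$ on $T$, call a map $\phi:T\to[n]$ \emph{good} if
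$c(\phi(e))=c(\phi(e'))$ whenever $e\sim_\Pi e'$. We claim that, if
$|T|=j\le p$, a uniformly random map is good with probability at least
\[
\alpha_j=r^{-b(2^{j-1}-1)}.
\]

This is clear for $j=1$. For $j>1$, let the first merge join $u$ and $u'$.
The later partitions induce a merge sequence $\Pi'$ on $T\setminus\{u'\}$. A
$k$-set containing both $u$ and $u'$ is equivalent only to itself. For any
other $k$-set $e$, let $\bar e$ be obtained by replacing $u'$ by $u$. Then
$e\sim_\Pi e'$ implies $\bar e\sim_{\Pi'}\bar e'$.

Fix $\phi$ on $T\setminus\{u,u'\}$. Let $\beta$ be the proportion of values
of $\phi(u)$ that give a good map for $\Pi'$. Classify these values by the
list of colours $c(\phi(e))$, over all $k$-sets $e$ with
$u\in e\subseteq T\setminus\{u'\}$. There are at most $r^b$ classes. So, with
probability at least $\beta^2r^{-b}$, the independent values $\phi(u)$ and
$\phi(u')$ lie in a common class. In that event
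$c(\phi(e))=c(\phi(\bar e))$ whenever $\bar e$ is defined, and $\phi$ is
good for $\Pi$. By induction and Cauchy--Schwarz,
\[
\mathbb E[\beta^2]\,r^{-b}\ge\alpha_{j-1}^2r^{-b}=\alpha_j .
\]
This proves the claim.

Since $b(2^{p-1}-1)<4^p/2$, we have $\alpha_p=\Omega(n^{-1/2})$. A random
map $[p]\to[n]$ fails to be injective with probability at most
$\binom p2/n$. So a good injection exists when $n$ is large.
\end{proof}

\section{Versteegen's conjecture}

\begin{lemma}\label{lem:even}
Suppose that the vertex set of a graph $H$ has a merge sequence in which the
two parts merged at each step are joined by an even number of edges. Then
$H$ is even-decomposable.
\end{lemma}

\begin{proof}
Deleting part of an independent set does not change the degrees of its other
vertices. So every step of an even decomposition can be split into
\emph{elementary steps}. An elementary step deletes either one vertex of
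even degree or two non-adjacent vertices of odd degree.

We use induction on $|V(H)|$. A single vertex is even-decomposable. Let the
first merge join $u$ and $u'$. By hypothesis they are non-adjacent. Form
$H'$ by replacing them with one vertex $w$ whose neighbourhood is the
symmetric difference $N(u)\triangle N(u')$. This preserves the parity of the
number of edges between any two parts of each later partition. So $H'$
satisfies the hypothesis, and it has a decomposition into elementary steps.

We imitate these steps in $H$. As long as $w$ remains, every other remaining
vertex has the same degree parity in the two graphs, and
$\deg w\equiv\deg u+\deg u'\pmod2$. So every step before the deletion of $w$
is valid in $H$. For the step deleting $w$ there are three cases.
\begin{itemize}
\item It deletes $w$ alone. Delete the independent set $\{u,u'\}$, whose
degree sum is even.
\item It deletes $\{w,z\}$, and $z$ is adjacent to neither $u$ nor $u'$.
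Delete the independent set $\{u,u',z\}$, whose degree sum is even.
\item It deletes $\{w,z\}$, and $z$ is adjacent to both $u$ and $u'$. Here
$z$ and $w$ have odd degree, so we may assume that $u$ has odd degree and
$u'$ has even degree. Delete $u'$, then $z$, then $u$. Each has even degree
when it is deleted.
\end{itemize}
There are no other cases, since $z$ is not adjacent to $w$. After this step
the two remaining graphs coincide, and we follow the rest of the
decomposition of $H'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}(b)]
Use the colouring of Theorem~\ref{thm:main}(a) with $k=2$ and $p=|V(H)|$.
Suppose that a copy of $H$, with vertex set $T$, has every colour an even
number of times. Let $\Pi$ be the merge sequence provided for $T$. Each
class of $\sim_\Pi$ is a union of colour classes of $\binom T2$, so it
contains an even number of edges of the copy. The classes of $\sim_\Pi$ are
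the complete bipartite graphs between merged parts. By
Lemma~\ref{lem:even}, $H$ is even-decomposable, a contradiction.
\end{proof}

\section{The Fibonacci threshold}

\begin{proof}[Proof of Theorem~\ref{thm:codes}(a)]
Take the colouring $c$ of Theorem~\ref{thm:pair} with $k=2$ and $p=d$. Regard
its colours as distinct elements of a prime field $\F_q$, with
$q=\exp(O((\log n)^{1-\eta}))$. Put $b=\binom d2$. Partition $\{0,1\}^n$
according to the values in $\F_q$ of the $b+1$ polynomials
\[
\sum_{u\in[n]}x_u
\qquad\text{and}\qquad
\sum_{u<v}c(uv)^j\,x_ux_v\quad(0\le j<b),
\]
where $0^0=1$. There are at most $q^{b+1}$ classes.

Fix a class and a $d$-dimensional subcube. Let $T$ be the set of free
coordinates of the subcube, and let $X\subseteq\{0,1\}^T$ be its
intersection with the class. We show that $|X|\le F_{d+1}$.

For $U\subseteq T$ and a colour $\gamma$, let
\[
Q_{\gamma,U}=\sum_{\{u,v\}\subseteq U,\ c(uv)=\gamma}x_ux_v .
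\]
Let $R_U$ be the quotient of $\F_q[x_u:u\in U]$ by the homogeneous ideal
generated by
\begin{equation}\label{eq:gens}
x_u^2\quad(u\in U),\qquad \sum_{u\in U}x_u,\qquad
Q_{\gamma,U}\quad(\text{all }\gamma).
\end{equation}

\emph{Step 1: $|X|\le\dim R_T$.}
We first show that each nonzero generator in \eqref{eq:gens}, for $U=T$,
agrees on $X$ with a polynomial of smaller degree. On $X$ we have
$x_u^2=x_u$, and $\sum_{u\in T}x_u$ is constant. Let $\gamma$ be a colour
appearing in $T$. At most $b$ colours appear in $T$. So some polynomial $P$
of degree less than $b$ equals $1$ at $\gamma$ and $0$ at all the other
colours in $T$. The sum
\[
\sum_{u<v}P(c(uv))\,x_ux_v
\]
is constant on the class. Substituting the fixed coordinates of the subcube
turns it into $Q_{\gamma,T}$ plus a polynomial of degree at most $1$, as
required.

The rest of this step is the standard Hilbert function bound. Choose a set
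$\mathcal M$ of monomials forming a basis of $R_T$. Every homogeneous
polynomial of degree $j$ is a linear combination of members of $\mathcal M$
plus a sum $\sum_ia_iG_i$, where the $G_i$ are generators and each $a_iG_i$
is homogeneous of degree $j$. On $X$, this last sum agrees with a polynomial
of degree less than $j$. By induction on the degree, every polynomial agrees
on $X$ with a linear combination of members of $\mathcal M$. Every function
$X\to\F_q$ is given by a polynomial, so $|X|\le|\mathcal M|$.

\emph{Step 2: $\dim R_U\le F_{|U|+1}$ for all $U\subseteq T$.}
If $|U|\le1$, then $\dim R_U=1$. Let $|U|\ge2$. Setting $x_u=0$ in
\eqref{eq:gens} shows that $R_U/(x_u)\cong R_{U\setminus\{u\}}$ for every
$u\in U$.

Choose a pair $uv$ that is uniquely coloured in $U$. Then $x_ux_v$ is one of
the generators, as is $x_u^2$. So multiplication by $x_u$ vanishes on the
ideal $(x_u,x_v)$ of $R_U$. It therefore induces a linear map from
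$R_U/(x_u,x_v)\cong R_{U\setminus\{u,v\}}$ onto $x_uR_U$. By induction,
\begin{align*}
\dim R_U&=\dim R_U/(x_u)+\dim x_uR_U\\
&\le\dim R_{U\setminus\{u\}}+\dim R_{U\setminus\{u,v\}}
\le F_{|U|}+F_{|U|-1}=F_{|U|+1}.
\end{align*}
The two steps give $|X|\le F_{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codes}(b)]
We use Zhu's duplication argument \cite{Zhu}. Let $C\subseteq\F_2^n$ have
density $\delta$, and let $\mathbf e_1,\dots,\mathbf e_n$ be the standard
basis. Choose $x\in\F_2^n$ and $i_1,i_2,\ldots\in[n]$ uniformly and
independently. For $Y\subseteq\F_2^j$, let
\[
\tau(Y)=\Pr\Bigl[x+\sum_{a=1}^jy_a\mathbf e_{i_a}\in C
\text{ for all }y\in Y\Bigr].
\]
Translating $Y$ does not change $\tau(Y)$.

Write $Y=(Y^0\times\{0\})\cup(Y^1\times\{1\})$ and put
\[
Y'=(Y^0\times\{00\})\cup(Y^1\times\{10,01\}).
\]
The event for $Y'$ says that the event for $Y$ holds with each of $i_j$ and
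$i_{j+1}$ as its last direction. Conditioning on $x,i_1,\dots,i_{j-1}$ and
applying Cauchy--Schwarz gives $\tau(Y')\ge\tau(Y)^2$.

Let $Y^+$ be $Y'$ with its last coordinate flipped. Passing from $Y$ to
$Y^+$ changes the pair $(|Y^0|,|Y^1|)$ into $(|Y^1|,|Y^0|+|Y^1|)$. Start
from $\{1\}\subseteq\F_2$ and apply this operation $d-1$ times. We obtain
$Y\subseteq\F_2^d$ with $|Y|=F_{d+1}$ and $\tau(Y)\ge\delta^{2^{d-1}}$.

If $C$ is a $(d,L,n)$-code with $L<F_{d+1}$, then the event for $Y$ can hold
only when two of $i_1,\dots,i_d$ coincide. So $\delta^{2^{d-1}}\le d^2/n$,
which is the claimed bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zhu}]
Since $G$ is connected and has a $K_4$ minor, its vertices can be
partitioned into four connected sets, every two of which are joined by an
edge. Fix a spanning tree in each set and one edge between each pair of
sets. The $16$ spanning trees of $K_4$ then give $16$ members of $X(G)$ in a
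$6$-dimensional subcube. As $F_7=13$, the codes of
Theorem~\ref{thm:codes}(a) for $d=6$ contain no copy of $X(G)$.
\end{proof}

\section{Hitting subcubes}\label{sec:hit}

Let $\gamma_d$ be the limit, as $n\to\infty$, of the least density of a
subset of $\{0,1\}^n$ meeting every $d$-dimensional subcube. Alon, Krech and
Szab\'o \cite{AKS} proved $\gamma_d\ge2^{-d-2}\log(d+2)$. Ellis, Ivan and
Leader \cite{EIL} proved $\gamma_d=O(2^{-d/8})$, and Alon \cite{Alon}
improved this to $2^{-d/2+o(d)}$.

The next theorem shows that $\gamma_d^{1/d}\to1/2$. A version of Peji\'c's
recent note \cite{Pejic} also takes up this question. I have not been able
to compare the bounds, so I claim no priority for this theorem. The proof
combines the linear algebra of \cite{EIL} with a random choice among
boundedly many labels, as in constructions of Tur\'an systems
\cite{Sid,Pejic}.

\begin{theorem}
For every $d\ge1$, we have $\gamma_d\le36d^22^{-d}$.
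\end{theorem}

\begin{proof}
Put $\rho=15d^22^{-d}$. We may assume that $\rho<1$. Identify vertices with
subsets of $[n]$. A subcube then has the form $\{S\cup I:I\subseteq T\}$,
with $|T|=d$ and $S\cap T=\emptyset$. For each multiple $r\ge0$ of $d$, we
construct a random set meeting all subcubes with $r\le|S|<r+d$. These
subcubes lie in the band $\{x:r\le|x|<r+2d\}$.

Let $V=\F_2^{r+3d}$ and fix a subspace $U$ of dimension $\min(4d,r+3d)$.
Choose $v_1,\dots,v_n\in V$ uniformly and independently, and let
$W_x=\operatorname{span}(v_i:i\in x)$. Call a vertex $x$ of the band
\emph{good} if the vectors $v_i$ with $i\in x$ are independent and
$W_x+U=V$. The first condition fails with probability at most
$2^{|x|-r-3d}\le2^{-d}$. The second fails with probability at most
$2^{r-d-|x|}\le2^{-d}$, by a union bound over the nonzero functionals on
$V/U$. Give $x$ the label $\lambda(x)=W_x\cap U$.

Consider a subcube all of whose vertices are good. Since $W_S+U=V$, each of
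its vertices satisfies $W_x=W_S+\lambda(x)$. The spaces $W_x$ are distinct
because $S\cup T$ is good, so the $2^d$ labels are distinct. For $i\in T$,
choose $u_i\in U$ with $u_i-v_i\in W_S$. Then
\[
\lambda(S\cup I)=\lambda(S)+\operatorname{span}(u_i:i\in I).
\]
Let $\mathcal A$ be the collection of all families of $2^d$ distinct
subspaces obtained in this way from a subspace of $U$ and $d$ vectors of
$U$. Then $|\mathcal A|\le2^{16d^2}\cdot2^{4d^2}$.

Mark each subspace of $U$ independently with probability $\rho$. The
probability that some family in $\mathcal A$ has no marked member is at most
$2^{20d^2}e^{-15d^2}\le2^{-d}$. In that event, select the whole band.
Otherwise, select the vertices that are not good and those with a marked
label. In both cases all the required subcubes are met.

Each vertex of the band is selected with probability at most
$\rho+3\cdot2^{-d}$, and each vertex lies in at most two bands. So the union
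over all $r$ has expected density at most
$(30d^2+6)2^{-d}\le36d^22^{-d}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N. Alon, Erasure list-decodable codes and Tur\'an hypercube
problems, \emph{Finite Fields Appl.} 100 (2024), 102513.

\bibitem{codes} N. Alon, Graph-codes, \emph{European J. Combin.} 116 (2024),
103880.

\bibitem{AKS} N. Alon, A. Krech and T. Szab\'o, Tur\'an's theorem in the
hypercube, \emph{SIAM J. Discrete Math.} 21 (2007), 66--72.

\bibitem{AHL} Y. Anbalagan, H. Huang, S. Lovett, S. Norin, A. Vetta and
H. Wu, Large supports are required for well-supported Nash equilibria,
\emph{Proc. APPROX/RANDOM 2015}.

\bibitem{CFLS} D. Conlon, J. Fox, C. Lee and B. Sudakov, The
Erd\H os--Gy\'arf\'as problem on generalized Ramsey numbers,
\emph{Proc. Lond. Math. Soc.} 110 (2015), 1--18.

\bibitem{grid} D. Conlon, J. Fox, C. Lee and B. Sudakov, On the grid Ramsey
problem and related questions, arXiv:1405.6587.

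\bibitem{EIL} D. Ellis, M.-R. Ivan and I. Leader, Tur\'an densities for
daisies and hypercubes, \emph{Bull. Lond. Math. Soc.} 56 (2024), 3838--3853.

\bibitem{EG} P. Erd\H os and A. Gy\'arf\'as, A variant of the classical
Ramsey problem, \emph{Combinatorica} 17 (1997), 459--467.

\bibitem{Haight} J. A. Haight, Difference covers which have small $k$-sums
for any $k$, \emph{Mathematika} 20 (1973), 109--118.

\bibitem{JJ} B. Janzer and O. Janzer, On locally rainbow colourings,
arXiv:2304.12260.

\bibitem{JT} J. R. Johnson and J. Talbot, Vertex Tur\'an problems in the
hypercube, \emph{J. Combin. Theory Ser. A} 117 (2010), 454--465.

\bibitem{LYY} L. Li, G. Yan and Z. Ye, A variant of the
Erd\H os--Gy\'arf\'as problem for $K_9$ and $K_{12}$, arXiv:2611.30718.

\bibitem{Mubayi} D. Mubayi, Edge-coloring cliques with three colors on all
4-cliques, \emph{Combinatorica} 18 (1998), 293--296.

\bibitem{Pejic} M. Peji\'c, On Tur\'an problems for hypercubes, daisies and
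hypergraph products, arXiv:2611.25244. Another version is titled \emph{A
note on Tur\'an densities of daisies and hypergraph products}.

\bibitem{Sid} A. Sidorenko, Upper bounds for Tur\'an numbers,
\emph{J. Combin. Theory Ser. A} 77 (1997), 134--147.

\bibitem{V} L. Versteegen, Upper bounds for linear graph codes,
arXiv:2310.19891.

\bibitem{Yip} F. Yip, A variant of the Erd\H os--Gy\'arf\'as problem for
$K_8$, arXiv:2409.16778.

\bibitem{Zhang} Y. Zhang, A subpolynomial bound for the odd-Ramsey numbers
of cliques, arXiv:2612.11800.

\bibitem{Zhu} D. G. Zhu, Series-parallel graphs and hypercube degeneracy,
arXiv:2503.16404.

\end{thebibliography}
\end{document}
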